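\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Qb{\overline{\mathbb Q}}
\def\K{{\mathcal K}}
\def\A{{\mathcal A}}
\def\cR{{\mathcal R}}
\def\E{{\mathcal E}}

\begin{document}

\title[Algebraic independence of Hecke--Mahler numbers]{Algebraic independence of Hecke--Mahler numbers and contracted rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all algebraic relations between the numbers $\sum_{k\ge0}\lfloor k\rho+t\rfloor\lambda^k$, where $\rho$ is any irrational real number, $t$ is any real number, and $\lambda$ is any algebraic number with $0<|\lambda|<1$. They are generated by five elementary families of linear relations. It follows that, for algebraic $\lambda\in(0,1)$, the parameters $\delta$ for which $x\mapsto\lambda x+\delta \bmod 1$ has an irrational rotation number are algebraically independent, up to the symmetry $\delta\mapsto2-\lambda-\delta$. A similar statement holds for the orbits in the limit set of such a map.
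\end{abstract}

\maketitle

\section{Introduction}

Let $\Qb\subset\C$ be the field of algebraic numbers.

\begin{definition}
For an irrational real number $\rho$ and a real number $t$, put
$$
S(\rho,t;z)=\sum_{k\ge0}\lfloor k\rho+t\rfloor z^k,\qquad S_\rho(z)=S(\rho,0;z).
$$
When $\lambda\in\Qb$ and $0<|\lambda|<1$, we call $S(\rho,t;\lambda)$ the \emph{Hecke--Mahler number} with slope $\rho$, intercept $t$ and base $\lambda$.
\end{definition}

These numbers govern the contracted rotations $f_{\lambda,\delta}(x)=\{\lambda x+\delta\}$ of $[0,1)$, where $0<\lambda<1$ and $0\le\delta<1$. An irrational $\rho\in(0,1)$ is the rotation number of $f_{\lambda,\delta}$ for a single value of $\delta$, namely
\begin{equation}\label{delta}
\delta(\lambda,\rho)=1-\lambda+\frac{(1-\lambda)^2}{\lambda}\,S_\rho(\lambda)
\end{equation}
(see \cite{Bu} and \cite[Theorem 3]{LN}). Laurent and Nogueira \cite{LN} deduced from the transcendence of $S_\rho(\lambda)$ that algebraic parameters always give a rational rotation number. Thus, for algebraic $\lambda$, the uncountable set $\E_\lambda$ of the numbers \eqref{delta} contains no algebraic number.

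Our purpose is to find every algebraic relation between the elements of $\E_\lambda$, and more generally between Hecke--Mahler numbers. Some linear relations are easy to see. Write $\xi\equiv\xi'$ when $\xi-\xi'\in\Qb$. For integers $a,b$ and $m\ge1$ we have
\begin{align}
S(\rho+a,t+b;\lambda)&\equiv S(\rho,t;\lambda),\tag{R1}\\
\lambda\, S(\rho,t+\rho;\lambda)&\equiv S(\rho,t;\lambda),\tag{R2}\\
S(-\rho,-t;\lambda)&\equiv-S(\rho,t;\lambda),\tag{R3}\\
S(m\rho,mt;\lambda)&=\textstyle\sum_{s=0}^{m-1}S(\rho,t+s/m;\lambda),\tag{R4}\\
S(\rho,t;\lambda)&=\textstyle\sum_{r=0}^{m-1}\lambda^rS(m\rho,t+r\rho;\lambda^m).\tag{R5}
\end{align}
Here (R4) is Hermite's identity for the integer part, and (R5) comes from sorting the indices modulo $m$. Our main result says that there is nothing else.

\begin{theorem}\label{main}
Let $\xi_1,\dots,\xi_m$ be Hecke--Mahler numbers with arbitrary slopes, intercepts and bases. The ideal of polynomials in $\Qb[X_1,\dots,X_m]$ vanishing at $(\xi_1,\dots,\xi_m)$ is generated by polynomials of degree one. Moreover, every relation $\sum c_i\xi_i\equiv0$ with $c_i\in\Qb$ is a linear combination of relations {\rm(R1)--(R5)}.
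\end{theorem}

In particular, $\xi_1,\dots,\xi_m$ are algebraically independent as soon as $1,\xi_1,\dots,\xi_m$ are linearly independent over $\Qb$. For the classical series $S_\rho$ we obtain the following statement.

\begin{theorem}\label{classical}
{\rm(i)} Let $\mathcal P$ be a set of irrational numbers such that $1,\rho,\rho'$ are linearly independent over $\Q$ for any two distinct $\rho,\rho'\in\mathcal P$. Then the numbers $S_\rho(\lambda)$, for $\rho\in\mathcal P$ and $\lambda\in\Qb$ with $0<|\lambda|<1$, are algebraically independent.

{\rm(ii)} Fix $\lambda\in\Qb$ with $0<|\lambda|<1$. Then the numbers $S_\rho(\lambda)$, where $\rho$ ranges over all irrational numbers in $(0,1/2)$, are algebraically independent.
\end{theorem}

For example, $\sum_{k\ge1}2^{-\lfloor k\alpha\rfloor}=S_{1/\alpha}(1/2)$ for irrational $\alpha>1$. These sums are therefore algebraically independent when $\alpha$ ranges over all irrational numbers larger than $2$.

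The transcendence of $S_\rho(\lambda)$ is due to Mahler \cite{Mah} for quadratic slopes and to Loxton and van der Poorten \cite{LP} in general. Bugeaud and Laurent \cite{BL} allowed an arbitrary intercept. Masser \cite{Mas} proved Theorem \ref{classical}(i) for one quadratic slope, and Adamczewski and Faverjon \cite{AF1} treated several quadratic slopes. Both works use the functional equation that comes from a periodic continued fraction. For other slopes, the algebraic independence results known to us need further hypotheses, such as unbounded partial quotients or restrictions on the bases; see \cite{Ad,Fl,LP,NST}. With no hypothesis on the slope, Luca, Ouaknine and Worrell \cite{LOW} obtained linear independence over $\Qb$ for a fixed slope and base. The recent papers \cite{Ng,SS} prove transcendence for further classes of words.

We now return to dynamics.

\begin{theorem}\label{offsets}
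Let $0<\lambda<1$ be algebraic. The set $\E_\lambda$ is invariant under $\delta\mapsto2-\lambda-\delta$, and its elements smaller than $1-\lambda/2$ are algebraically independent. Hence a subfield of $\R$ of transcendence degree $d$ contains at most $2d$ parameters $\delta$ for which $f_{\lambda,\delta}$ has an irrational rotation number.
\end{theorem}

The case $d=0$ is \cite[Theorem 1]{LN}.

When $\delta\in\E_\lambda$, the map $f=f_{\lambda,\delta}$ permutes its limit set $C=\bigcap_{k\ge1}f^k([0,1))$, which contains $0$. The non-zero points of $C$ were shown to be transcendental by Bugeaud, Kim, Laurent and Nogueira \cite{BKLN} when $1/\lambda$ is an integer, and in \cite{LOW} for all algebraic $\lambda$.

\begin{theorem}\label{cantor}
Let $0<\lambda<1$ be algebraic and let $\delta\in\E_\lambda$. If $0,x_1,\dots,x_m$ lie on pairwise distinct orbits of the bijection $f:C\to C$, then $\delta,x_1,\dots,x_m$ are algebraically independent.
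\end{theorem}

The main step of the proof shows that the gradient of any polynomial relation is orthogonal to a non-zero \emph{algebraic} vector. This allows one variable to be removed. To find the vector, we look at the series at a large scale $T$. Each number is then the sum of an algebraic number of height $O(T)$ and of a small remainder, which is a power series in a few monomials. If some remainder is a transcendental series, the vector comes from a derivation. Otherwise all remainders are rational, and the vector comes from the first error term at a larger scale.

Several ingredients have earlier sources. Passing to a limit along the continued fraction goes back to \cite{LP}. The sparse set on which a Sturmian sequence differs from its shift is central in \cite{LOW}. Lemma \ref{count} is a version of Mahler's auxiliary function argument, close to those of Corvaja and Zannier \cite{CZ} and of Adamczewski and Faverjon \cite{AF2}. The separation of bases in Section 5.2 is akin to the purity theorems used in \cite{AF1}. Linearizing a relation of minimal degree and applying Evertse's theorem is Nishioka's method for lacunary series \cite{Ni}.

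Section 2 derives Theorems \ref{main} and \ref{classical} from a statement on reduced families, Theorem \ref{reduced}. Sections 3 and 4 contain the arithmetical tools and the expansion at a given scale. Theorem \ref{reduced} is proved in Section 5, and Theorems \ref{offsets} and \ref{cantor} in Section 6. Two elementary lemmas on rotations are placed in an Appendix.

\section{Linear relations}

\begin{definition}
A finite family of triples $(\rho_j,t_j,\lambda_j)$ is \emph{reduced} if, for any $i\ne j$, one of the following holds:
\begin{itemize}
\item[(a)] $\lambda_i$ and $\lambda_j$ are multiplicatively independent;
\item[(b)] $\lambda_i=\lambda_j$, and $1,\rho_i,\rho_j$ are linearly independent over $\Q$;
\item[(c)] $\lambda_i=\lambda_j$, $\rho_i=\rho_j$ and $t_i-t_j\notin\Z+\Z\rho_i$.
\end{itemize}
\end{definition}

\begin{theorem}\label{reduced}
The Hecke--Mahler numbers attached to a reduced family are algebraically independent.
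\end{theorem}

We assume this result for the rest of the section.

\subsection{Proof of Theorem \ref{main}}
Multiplicatively dependent bases have a common power with positive exponents, because their moduli lie in $(0,1)$. By (R5) we can therefore express the $\xi_i$ linearly in numbers whose bases are pairwise equal or multiplicatively independent.

Consider those with a given base, and group their slopes according to the space $\Q+\Q\rho$. In each group the slopes can be written $n_j\vartheta+s_j/N$ with integers $n_j\neq0$ and $s_j$, where $\vartheta$ depends on the group and $N$ does not. Apply (R5) with the modulus $N$, and then (R1), (R3) and (R4). Only the slope $N\vartheta$ remains in each group. Finally, (R1) and (R2) allow us to keep a single intercept in each class modulo $\Z+\Z N\vartheta$.

Using only (R1)--(R5), we have written $\xi=L\zeta+b$, where the matrix $L$ and the vector $b$ have algebraic entries, and $\zeta$ comes from a reduced family. By Theorem \ref{reduced}, a polynomial over $\Qb$ vanishes at $\xi$ if and only if it vanishes on the affine subspace $b+\operatorname{Im}L$. This gives the first assertion. Also, $\sum c_i\xi_i\equiv0$ if and only if $(c_1,\dots,c_m)L=0$, which gives the second one. \qed

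\subsection{Proof of Theorem \ref{classical}}
In both cases it suffices to express the numbers in terms of a reduced family and to check that their coefficient vectors are linearly independent.

(i) Only finitely many bases need be considered. In each class of multiplicatively dependent bases $\lambda_i$, choose a common power $\mu=\lambda_i^{m_i}$ with all $m_i\ge2$. By (R5) and (R4),
$$
S_\rho(\lambda_i)=\sum_{0\le r,s<m_i}\lambda_i^r\,S\Big(\rho,\frac{r\rho+s}{m_i};\mu\Big).
$$
The distinct triples on the right form a reduced family, so we may treat each pair $(\rho,\mu)$ separately. Suppose that all coefficients cancel in a non-trivial combination $\sum c_iS_\rho(\lambda_i)$. Let $m$ be the largest $m_i$ with $c_i\ne0$. The intercept $(r\rho+1)/m$ gives $\sum_{m_i=m}c_i\lambda_i^r=0$ for $0\le r<m$. The $\lambda_i$ involved are distinct $m$-th roots of $\mu$, so this Vandermonde system has only the zero solution, a contradiction.

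(ii) Take distinct slopes in $(0,1/2)$ and group them as in Section 2.1. After changing signs by (R3), the slopes of a group are $\rho_i=n_i\vartheta+s_i/N$ with $n_i\ge1$, and the pairs $(n_i,\,s_i\bmod N)$ are distinct. By (R5), (R1) and (R4),
$$
S_{\rho_i}(\lambda)\equiv\sum_{r=0}^{N-1}\lambda^r\sum_{b\in B_{i,r}}S(N\vartheta,r\vartheta+b;\lambda^N),
\qquad B_{i,r}=\{b\in\Q/\Z:\ n_ib=rs_i/N\}.
$$
The distinct triples again form a reduced family. Cancellation in a non-trivial combination means that $\sum_ic_i\mathbf 1_{B_{i,r}}=0$ for every $r$. Let $n$ be the smallest $n_i$ with $c_i\ne0$. Multiply by $\exp(2\pi\sqrt{-1}\,nb)$ and sum over $b$. We get $\sum_{n_i=n}c_i\exp(2\pi\sqrt{-1}\,rs_i/N)=0$ for $0\le r<N$, which is again impossible. \qed

\section{Algebraic numbers at a given scale}

Fix a number field $K\subset\C$ and a finitely generated subgroup $\Lambda$ of $K^*$. Let $h$ be the absolute logarithmic Weil height. We recall that $h$ induces a norm on $\Lambda\otimes\R$, and that $|\log|a||\le[K:\Q]h(a)$ for $a\in K^*$ (Liouville's inequality).

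\subsection{A valued field}
To avoid repeated extraction of subsequences, we fix a non-principal ultrafilter on the set of positive integers $n$. All limits, all symbols $O$ and $o$ involving $n$, and the words \emph{almost all $n$} refer to it. Sequences that agree for almost all $n$ are identified. Thus a sequence with values in a finite set is constant. The index $n$ is usually omitted.

A \emph{scale} is a sequence $T=(T_n)$ of positive real numbers tending to infinity. Consider the complex sequences $a$ with $|a_n|\le\exp(O(T_n))$, and put
$$
v(a)=-\lim\frac{\log|a_n|}{T_n}\in\R\cup\{+\infty\}.
$$
The quotient $\Omega$ of this ring by the ideal $\{v=+\infty\}$ is a field containing $\C$, and $v$ is a non-archimedean valuation on it. The field $\Omega$ is complete, by the usual diagonal argument; it is Robinson's valued field \cite{LR}. It makes sense to say that an element of $\Omega$ tends to a complex number, and the elements with $v>0$ tend to $0$.

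Let $\K$ and $\K_0$ be the fields of sequences in $K$ with $h(a_n)=O(T_n)$ and $h(a_n)=o(T_n)$ respectively. By Liouville's inequality, $\K$ embeds in $\Omega$, and $v$ vanishes on $\K_0^*$. More precisely, given $s_1,\dots,s_r\in\K^*$, there is a constant $C_0$ such that
\begin{equation}\label{liouville}
v(\Phi(s_1,\dots,s_r))\le C_0D
\end{equation}
whenever $\Phi$ is a Laurent polynomial over $\K_0$ with exponents in $[-D,D]^r$ and $\Phi(s_1,\dots,s_r)\ne0$. Indeed, the height of this value is at most $2D\sum h(s_i)+o(T)$.

\subsection{Sums of monomials}
A \emph{monomial} is an element of $\K$ whose terms lie in $\Lambda$. We use the following consequence of the Subspace Theorem, due to Evertse \cite[Theorem 2]{Ev}. Absolute values are normalized to satisfy the product formula.

\begin{theorem}\label{evertse}
Let $\Sigma$ be a finite set of places of $K$ containing the archimedean ones, let $\emptyset\ne\Sigma'\subset\Sigma$, $r\ge1$ and $\varepsilon>0$. There is $c>0$ such that, for all algebraic integers $y_1,\dots,y_r\in K$ with no vanishing non-empty subsum,
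$$
\prod_{w\in\Sigma'}|y_1+\dots+y_r|_w\ \prod_{i=1}^r\prod_{w\in\Sigma}|y_i|_w\ \ge\ c\,\|y\|^{-\varepsilon}\prod_{w\in\Sigma'}\max_i|y_i|_w ,
$$
where $\|y\|$ is the largest modulus of a conjugate of one of the $y_i$.
\end{theorem}

\begin{lemma}\label{units}
Let $\gamma_1,\dots,\gamma_r$ be monomials, pairwise distinct modulo $\K_0^*$, and let $c_1,\dots,c_r\in\K_0^*$. Then $v(\sum c_i\gamma_i)=\min v(\gamma_i)$.
\end{lemma}

\begin{proof}
Choose a positive integer $b$ such that $b\lambda^{\pm1}$ is integral for each $\lambda$ in a finite generating set of $\Lambda$. Choose $\Sigma$ so that $b$ and the elements of $\Lambda$ are $\Sigma$-units. Multiply all the $c_i\gamma_i$ by a common denominator of the $c_i$, of size $\exp(o(T))$, and by a power $b^{O(T)}$. We obtain algebraic integers $y_i$ with $\|y\|=\exp(O(T))$ and $\prod_{w\in\Sigma}|y_i|_w=\exp(o(T))$.

Suppose that some subsum vanishes, and let $y_1+\dots+y_s=0$ be a minimal one. Apply Theorem \ref{evertse} to $y_1,\dots,y_{s-1}$ with $\Sigma'=\Sigma$ and arbitrary $\varepsilon$. It gives $\prod_{w\in\Sigma}\max_{i\le s}|y_i|_w\le\exp(o(T))$. Hence $h(y_1/y_s)=o(T)$, contrary to the hypothesis. So no subsum vanishes. Now apply Theorem \ref{evertse} with $\Sigma'$ reduced to the place given by $K\subset\C$. It gives $|\sum y_i|\ge\exp(-o(T))\max|y_i|$, as required.
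\end{proof}

Let $\Gamma$ be a finitely generated group of monomials, and put $E=\K_0(\Gamma)$. The group $\Gamma/(\Gamma\cap\K_0^*)$ is torsion-free. Let $x_1,\dots,x_d\in\Gamma$ lift a basis of it. Denote by $\A$ the ring of formal series $\sum_{\nu\in\Z^d}c_\nu x^\nu$, with $c_\nu\in\K_0$, whose support satisfies an inequality
\begin{equation}\label{cone}
\|\nu\|\le C_1v(x^\nu)+C_2 .
\end{equation}
The positive constants $C_1,C_2$ may depend on the series. Such a series has finitely many terms below any given valuation, so it converges in $\Omega$. By Lemma \ref{units}, the valuation of its sum is the least valuation of its terms. We may thus regard $\A$ as a subring of $\Omega$. In particular, $x_1,\dots,x_d$ are algebraically independent over $\K_0$.

\subsection{A lemma of independence}

\begin{lemma}\label{count}
Elements of $\A$ that are algebraically independent over $E$ are algebraically independent over $\K$.
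\end{lemma}

\begin{proof}
Suppose not. The elements then become dependent over $E(s_1,\dots,s_r)$ for some $s_1,\dots,s_r\in\K$ algebraically independent over $E$. Comparing transcendence degrees, we see that $s_1,\dots,s_r$ are dependent over the fraction field of $\A$. After discarding some of them, we have
\begin{equation}\label{rel}
\sum_{j=0}^gb_js_r^j=0,\qquad b_j\in\A[s_1,\dots,s_{r-1}],\quad b_g\ne0,\quad g\ge1 .
\end{equation}
Finitely many series occur as coefficients in the $b_j$. We choose $C_1,C_2$ valid for all of them.

For a large integer $D$, let $V$ be the $\K_0$-span of the products $x^\nu s^\mu$ with all exponents in $[0,D]$. Its dimension is $(D+1)^{d+r}$. Division by \eqref{rel} gives, for $\Phi\in V$,
$$
b_g^D\,\Phi=\sum_\mu f_\mu(\Phi)\,s^\mu,\qquad 0\le\mu_r<g,\quad 0\le\mu_i\le O(D)\ \ (i<r).
$$
Here $f_\mu:V\to\A$ is $\K_0$-linear. Each $f_\mu(\Phi)$ is a $\K_0$-combination of products of one $x^\nu$, with $\nu\in[0,D]^d$, and of at most $D$ coefficient series of the $b_j$. So its support satisfies $\|\nu\|\le C_1v(x^\nu)+O(D)$.

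Fix a large constant $C_3$, and require that no $f_\mu(\Phi)$ contain a term of valuation at most $C_3D$. There are $O(D^{r-1})$ indices $\mu$, and $O(D^d)$ such terms for each of them. For large $D$, these $O(D^{d+r-1})$ linear conditions are satisfied by some non-zero $\Phi\in V$. Then $v(\Phi)\ge(C_3-C_4)D$, where $C_4$ depends only on \eqref{rel}. This contradicts \eqref{liouville} if $C_3>C_0+C_4$.
\end{proof}

\section{Thin series}

In this section $\lambda\in\Lambda$ is fixed, with $0<|\lambda|<1$.

\subsection{Series in one base}
Let $\Z_T$ be the totally ordered group of integer sequences $e=O(T)$. Put $\ell(e)=\lim e/T$. Then $\lambda^e$ is a monomial of valuation $\ell(e)\log(1/|\lambda|)$, and it lies in $\K_0$ exactly when $\ell(e)=0$.

Let $M$ be a finitely generated subgroup of $\Z_T$ containing $\Z$. Since $M/\Z$ is torsion-free, we can write $M=\Z\oplus M'$. Let $\cR(\lambda,M)$ be the ring of formal series $\sum_{e\in M'}c(e)\lambda^e$, with $c(e)\in K$, whose support satisfies an inequality $\|e\|\le C_1\ell(e)+C_2$ with $C_1>0$. Here $\|\cdot\|$ is a norm on $M\otimes\R$. The finite sums form the subring $K[\lambda^M]$. Every series of $\cR(\lambda,M)$ converges in $\Omega$, and its sum lies in $\A$ when $\Gamma\supset\lambda^M$.

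\begin{lemma}\label{lead}
Let $y$ be a non-zero vector in $\cR(\lambda,M)^s$. There is $f\in M'$ such that $\lambda^{-f}y$ tends to a non-zero vector of $K^s$. In particular $\min_iv(y_i)=v(\lambda^f)$, and $\cR(\lambda,M)$ embeds in $\Omega$.
\end{lemma}

\begin{proof}
The union of the supports has finitely many elements with $\ell(e)$ below any given bound. It therefore has a least element $f$. For any other element $e$, the difference $e-f$ is positive and does not lie in $\Z$, so $\lambda^{e-f}\to0$. Only finitely many $e$ have $\ell(e)=\ell(f)$. The remaining ones contribute to $\lambda^{-f}y$ a sum of positive valuation. Hence $\lambda^{-f}y$ tends to the vector of coefficients at $f$.
\end{proof}

\begin{definition}
A series $\sum_{e\in M}u(e)\lambda^e$ is \emph{thin} if $u:M\to K$ takes finitely many values, and if its support stays at a bounded distance from a finite union of half-lines $\R_+\omega_j\subset M\otimes\R$ with $\ell(\omega_j)=1$.
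\end{definition}

Grouping the exponents modulo $\Z$ turns a thin series into an element of $\cR(\lambda,M)$. Thin series form a $K[\lambda^M]$-module, and they remain thin when $M$ is enlarged.

\subsection{Algebraic thin series}
The next lemma is in the tradition of the rationality theorems of Fatou, P\'olya and B\'ezivin \cite{Be}.

\begin{lemma}\label{rational}
If a thin series $G$ is algebraic over $K(\lambda^M)$, then $RG\in K[\lambda^M]$ for some non-zero $R\in K[\lambda^M]$.
\end{lemma}

\begin{proof}
Write $\omega_j=(\alpha_j,\omega_j')\in\R\oplus(M'\otimes\R)$. As $\ell$ vanishes on $\Z$, each $\omega'_j$ is non-zero. Choose a homomorphism $\chi:M'\to\Z$ whose linear extension vanishes at no $\omega_j'$. Let $\partial$ be the derivation of $\cR(\lambda,M)$ that multiplies the coefficient at $e\in M'$ by $\chi(e)$. It preserves $K(\lambda^M)$, hence also the finite extension generated by $G$. So $G,\partial G,\partial^2G,\dots$ are linearly dependent over $K[\lambda^M]$. By Leibniz's rule, a relation between them can be written
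$$
\sum_{s=0}^r\partial^s(R_sG)=0,\qquad R_s\in K[\lambda^M],\quad R_r\ne0 .
$$

The series $R_sG$ are thin, with the same half-lines. A point $(m,e)\in\Z\oplus M'$ of one of their supports satisfies, for some $j$,
$$
m=\alpha_j\ell(e)+O(1),\qquad \chi(e)=\chi(\omega'_j)\ell(e)+O(1).
$$
The coefficient of $R_sG$ at $e\in M'$ therefore has the form $\sum_\alpha c_{s,\alpha}(e)\lambda^{\lfloor\alpha\ell(e)\rfloor}$. Here $\alpha$ runs over the distinct numbers $\alpha_j$, and the $c_{s,\alpha}(e)$ belong to a fixed finite set. Thus
$$
\sum_\alpha\lambda^{\lfloor\alpha\ell(e)\rfloor}\sum_{s=0}^rc_{s,\alpha}(e)\chi(e)^s=0 .
$$
Suppose that $\ell(e)$ is large and that some $c_{s,\alpha}(e)$ is non-zero. Take the least such $\alpha$. Since $|\chi(e)|$ is comparable to $\ell(e)$, the corresponding inner sum is bounded away from $0$. The other inner sums are $O(\ell(e)^r)$, and their factors are exponentially smaller in $\ell(e)$. This is impossible. So all $c_{s,\alpha}(e)$ vanish when $\ell(e)$ is large, and $R_rG$ is a finite sum.
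\end{proof}

\subsection{Expansion of Hecke--Mahler series}
A \emph{sparse polynomial} is a sequence of polynomials in $K[z]$ of degree $O(T)$, with a bounded number of terms, and with coefficients in a fixed finite set. Its value at $\lambda$ lies in $K[\lambda^M]$ for a suitable $M$. Conversely, every element of $K[\lambda^M]$ becomes such a value after multiplication by a suitable $\lambda^e$.

A \emph{sparse series} is a sequence of power series with coefficients in a fixed finite subset of $K$, such that the number of terms with exponent in an interval of length $T$ is bounded, independently of the interval and of $n$.

\begin{lemma}\label{expansion}
Let $(\rho_j,t_j)$, $1\le j\le J$, be slopes and intercepts, and let $T$ be a scale. There is a sparse polynomial
$$
Q(z)=(1-z)\prod_{j=1}^J(1-z^{q_j}),\qquad q_j\le T,\quad q_j\to\infty,
$$
independent of $\lambda$, with the following property. For every $K$-linear combination $u(z)$ of the series $S(\rho_j,t_j;z)$, we have
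$$
Qu=N+G .
$$
Here $N$ is a sequence of polynomials of degree at most $JT$ with $N(\lambda)\in\K$, while $G$ is a sparse series, and $G(\lambda)$ is the sum in $\Omega$ of a thin series.
\end{lemma}

\begin{proof}
Consider first one pair $(\rho,t)$. Let $p/q$ and $p'/q'$ be the consecutive convergents of $\rho$ with $q\le T<q'$. In the notation of Lemma \ref{returns} of the Appendix,
$$
(1-z)(1-z^q)S(\rho,t;z)=(1-z)\sum_{k<q}\lfloor k\rho+t\rfloor z^k+pz^q\ \pm\ (1-z)z^q\sum_{i\ge0}z^{d_i}.
$$
The first two terms form an integer polynomial of degree at most $T$ with coefficients $O(T)$. Its value at $\lambda$ has height $O(T)$. The series $\sum z^{d_i}$ is sparse, because its gaps exceed $T$.

Let us evaluate $\sum\lambda^{d_i}$ in $\Omega$. It is $0$ if $d_0/T\to\infty$. It is $\lambda^{d_0}$ if $d_0=O(T)$ and $q'/T\to\infty$. In the remaining case $d_0,q,q'\in\Z_T$. For each $i$, the integer $b_i\in[0,i]$ is then constant for almost all $n$, and the sum equals $\sum_i\lambda^{d_0+iq'+b_iq}$. We have $|b_i-\bar\beta i|\le1$, where $\bar\beta=\lim\beta\in[0,1]$. The exponents thus stay at a bounded distance from the half-line spanned by $q'+\bar\beta q$ in $M\otimes\R$, for any $M$ containing $d_0,q,q'$. Since $\ell(q'+\bar\beta q)\ge1$, the series is thin.

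The lemma follows on multiplying by the other factors of $Q$ and taking linear combinations.
\end{proof}

\section{Proof of Theorem \ref{reduced}}

\subsection{Removing one variable}
Fix a reduced family of $J$ triples, and let $\Lambda$ be the group generated by its bases. By a \emph{system} we mean numbers $\eta_1,\dots,\eta_m$ of the following kind. The indices are partitioned into sets $I_\lambda$, indexed by the bases. For $i\in I_\lambda$ we have $\eta_i=u_i(\lambda)$, where $u_i(z)$ is a $\Qb$-linear combination of the series $S(\rho_j,t_j;z)$ with $\lambda_j=\lambda$. The coefficient vectors of the $u_i$, $i\in I_\lambda$, are required to be linearly independent. We write $P_i$ for $\partial P/\partial X_i$.

\begin{lemma}\label{key}
Let $\eta=(\eta_1,\dots,\eta_m)$ be a system with $m\ge1$, and let $P\in\Qb[X_1,\dots,X_m]$ vanish at $\eta$. There are a base $\lambda$ and algebraic numbers $w_i$, $i\in I_\lambda$, not all zero, such that
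$$
\sum_{i\in I_\lambda}w_iP_i(\eta)=0 .
$$
\end{lemma}

This implies Theorem \ref{reduced}. Indeed, suppose that some system is algebraically dependent. Choose one with $m$ minimal, and then a non-zero relation $P$ of minimal degree. The polynomial $\sum w_iP_i$ vanishes at $\eta$ and has smaller degree, so it is zero. After an invertible linear change of the variables $X_i$, $i\in I_\lambda$, the polynomial $P$ omits one variable. This change turns $\eta$ into another system. We obtain a dependent system of $m-1$ numbers, which contradicts the choice of $m$, and is absurd if $m=1$.

We now prove Lemma \ref{key}. Let $K$ contain the bases and the coefficients of $P$ and of the $u_i$. Apply Lemma \ref{expansion} at the scale $T_n=n$, and write $Qu_i=N_i+G_i$. For $i\in I_\lambda$, put $g_i=G_i(\lambda)\in\Omega$. Then
\begin{equation}\label{eta}
\eta_i=\frac{N_i(\lambda)+g_i}{Q(\lambda)},\qquad N_i(\lambda)\in\K,\quad Q(\lambda)\in\K^* .
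\end{equation}
Choose $M_\lambda$ so that the $g_i$, $i\in I_\lambda$, are thin series in $\cR(\lambda,M_\lambda)$. Put $E_\lambda=K(\lambda^{M_\lambda})$, and let $\Gamma$ be generated by all the groups $\lambda^{M_\lambda}$. Call a base $\lambda$ \emph{active} if some $g_i$ with $i\in I_\lambda$ is transcendental over $E_\lambda$.

\subsection{The case of an active base}
We first choose a convenient active base. The homomorphism $\theta=-\log|\cdot|$ is positive at every base, and distinct bases are not proportional in $\Lambda\otimes\R$. So there is a homomorphism $\psi:\Lambda\to\R$ for which the ratios $\psi(\mu)/\theta(\mu)$ at the bases $\mu$ are distinct. Let $\lambda$ be the active base with the least ratio, and put $\phi=\psi-\theta\,\psi(\lambda)/\theta(\lambda)$. Then $\phi(\lambda)=0$, and $\phi(\mu)>0$ for every other active base $\mu$.

Let $(g_i)_{i\in I'}$, with $I'\subset I_\lambda$, be a transcendence basis of $E_\lambda(g_i:i\in I_\lambda)$ over $E_\lambda$. It is not empty.

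\medskip
\noindent\emph{Claim. The $g_i$, $i\in I'$, are algebraically independent over $E(g_i:i\notin I_\lambda)$.}
\medskip

Let $\mathcal B\subset\A$ be the ring generated by $\K_0[\Gamma]$ and by the $g_i$ attached to the other active bases. The field in the Claim is algebraic over the fraction field of $\mathcal B$. So it suffices to show that elements $y_1,\dots,y_s$ of $\cR(\lambda,M_\lambda)$ that are linearly independent over $E_\lambda$ are linearly independent over $\mathcal B$. Suppose that $\sum b_ly_l=0$ with $b_l\in\mathcal B$ not all zero.

The map $\gamma\mapsto\lim\phi(\gamma_n)/T_n$ vanishes on $\Gamma\cap\K_0^*$. It thus defines a linear form $\bar\phi$ on $\Gamma/(\Gamma\cap\K_0^*)=\Z^d$. This form vanishes on the image $L$ of $\lambda^{M_\lambda}$. For another active base $\mu$ we have $\bar\phi(\mu^e)=\phi(\mu)\ell(e)$ with $\phi(\mu)>0$. Consequently the support of an element of $\mathcal B$ meets every half-space $\{\bar\phi\le c\}$ in a finite set: this holds for the generators, and it is preserved by sums and products. In particular, the support meets every coset of $L$ in a finite set.

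The $y_l$ are supported in $L$. Restrict the relation to a coset of $L$ that meets the support of some $b_l$, and divide by a monomial. We obtain a non-trivial relation
$$
\sum b'_ly_l=0,\qquad b'_l\in\K_0[\lambda^{M_\lambda}].
$$
Now write $M_\lambda=M_0\oplus M_1$, where $M_0$ is the kernel of $\ell$, and put $k_0=K(\lambda^{M_0})\subset\K_0$. The monomials $\lambda^e$, $e\in M_1$, are distinct modulo $\K_0^*$. In terms of them, the $y_l$ are series with coefficients in $k_0$, and the $b'_l$ are finite sums with coefficients in $\K_0$. The relation holds coefficient by coefficient. Apply to it a $k_0$-linear form $\K_0\to k_0$ that does not kill all coefficients of the $b'_l$. The result is a non-trivial relation between the $y_l$ over $E_\lambda$. This proves the Claim.

Choose among the $g_i$, $i\notin I_\lambda$, a transcendence basis of $E(g_i:i\notin I_\lambda)$ over $E$. By the Claim and Lemma \ref{count}, its union with $(g_i)_{i\in I'}$ is algebraically independent over $\K$. Hence $(g_i)_{i\in I'}$ is a transcendence basis of $\K(g_1,\dots,g_m)$ over $\mathcal L=\K(g_i:i\notin I_\lambda)$.

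Let $\partial$ be the $\mathcal L$-derivation of $\K(g_1,\dots,g_m)$ that takes the value $1$ at one element of this basis and $0$ at the others. For $i\in I_\lambda$, differentiate the minimal equation of $g_i$ over $E_\lambda(g_j:j\in I')$. This shows that $\partial g_i$ lies in the fraction field of $\cR(\lambda,M_\lambda)$. Applying $\partial$ to $P(\eta)=0$ and using \eqref{eta}, we get
$$
\sum_{i\in I_\lambda}P_i(\eta)\,\partial g_i=0 .
$$
Clear the denominators of the $\partial g_i$, divide by the monomial $\lambda^f$ given by Lemma \ref{lead}, and pass to the limit. Since the $P_i(\eta)$ are fixed complex numbers, this proves Lemma \ref{key} in the present case.

\subsection{The case without an active base}
By Lemma \ref{rational}, there are sparse polynomials $R_\lambda$ and $B_i$ such that $R_\lambda(\lambda)\ne0$ and $R_\lambda(\lambda)g_i=B_i(\lambda)$ for $i\in I_\lambda$. For such $i$, put
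$$
a_i=\frac{(R_\lambda N_i+B_i)(\lambda)}{(R_\lambda Q)(\lambda)}\in\K,
\qquad
W_i=R_\lambda Qu_i-(R_\lambda N_i+B_i)=R_\lambda G_i-B_i .
$$
Then $\eta=a$ in $\Omega$. Since $\K$ embeds in $\Omega$, we have the exact equality
\begin{equation}\label{exact}
P(a_1,\dots,a_m)=0\quad\hbox{for almost all }n .
\end{equation}
For almost all $n$ we also have the equality of complex numbers
\begin{equation}\label{error}
\eta_i-a_i=\frac{W_i(\lambda)}{(R_\lambda Q)(\lambda)} .
\end{equation}

\medskip
\noindent\emph{Size of the error.}
The series $W_i$ is sparse, say with at most $C$ terms in any interval of length $T$. Cut it into \emph{blocks} wherever two consecutive exponents differ by at least $T/C$. Each block has at most $C$ terms, and its exponents lie in an interval of length less than $T$.

For almost all $n$, some block of $W_i$ does not vanish at $\lambda$. To see this, fix $n$ and write $W_i=\sum w_kz^k$. If every block vanished at $\lambda$, each tail $\sum_{k\ge0}w_{r+k}\lambda^k$ would reduce to a part of one block. The tails would then take only finitely many values. As $W_i$ differs from $R_\lambda Qu_i$ by a polynomial, this contradicts Lemma \ref{tails} of the Appendix.

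Let $e_i$ and $e_i^+$ be the smallest and the largest exponent in the first block that does not vanish at $\lambda$. This block, divided by $z^{e_i}$, is a sparse polynomial. By Lemma \ref{lead} and its proof, the value of the block at $\lambda$ has modulus at least $\kappa|\lambda|^{e_i^+}$, with $\kappa>0$ independent of $n$. The later blocks contribute $O(|\lambda|^{e_i^++T/C})$. Therefore
\begin{equation}\label{size}
\log|\eta_i-a_i|=e_i\log|\lambda|+O(T)\qquad(i\in I_\lambda).
\end{equation}
Since $\eta_i=a_i$ in $\Omega$, it follows that $e_i/T\to\infty$.

\medskip
\noindent\emph{A larger scale.}
Put $e=\min_ie_i$ and $T'=e/(J+1)$. Primes will mark the objects attached to the scale $T'$. As $T=o(T')$, we have $a_i\in\K_0'$ and $(R_\lambda Q)(\lambda)\in(\K_0')^*$. By \eqref{size},
$$
0<\sigma:=\min_iv'(\eta_i-a_i)<\infty .
$$
Apply Lemma \ref{expansion} at the scale $T'$, and write $Q'u_i=N_i'+G_i'$. We claim that, for $i\in I_\lambda$, the element
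$$
Y_i=Q'(\lambda)W_i(\lambda)\in\Omega'
$$
belongs to $\cR(\lambda,M)$ for some finitely generated $M\subset\Z_{T'}$.

Indeed, the difference
$$
Q'W_i-R_\lambda QG'_i=R_\lambda QN'_i-Q'(R_\lambda N_i+B_i)
$$
is a polynomial of degree at most $JT'+O(T)<e$. Writing $[\,\cdot\,]_{<e}$ for the terms of degree less than $e$, we get
$$
Q'W_i=R_\lambda QG'_i-[R_\lambda QG'_i]_{<e}+[Q'W_i]_{<e} .
$$
At $z=\lambda$, the first term on the right is a thin series at the scale $T'$. The second term is a sparse polynomial at that scale. If $Q'=\sum_sc_sz^s$, the value of the third term is
$$
\sum_sc_s\lambda^s\,[W_i]_{<e-s}(\lambda).
$$
Since $e-s\le e_i$, every complete block in $[W_i]_{<e-s}$ vanishes at $\lambda$, and at most $C$ other terms remain. So this value is also that of a sparse polynomial at the scale $T'$. The claim follows.

\medskip
\noindent\emph{Linearization.}
For each base $\lambda$, put
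$$
Z_\lambda=\sum_{i\in I_\lambda}P_i(a)(\eta_i-a_i)=\frac{1}{(R_\lambda QQ')(\lambda)}\sum_{i\in I_\lambda}P_i(a)Y_i ,
$$
where we have used \eqref{error}. Taylor's formula at $a$, together with \eqref{exact} and $P(\eta)=0$, gives
\begin{equation}\label{taylor}
v'\Big(\sum_\lambda Z_\lambda\Big)\ge2\sigma .
\end{equation}

Each factor $1-\lambda^q$ of $Q'(\lambda)$ either lies in $(\K_0')^*$ or differs from $1$ by an element of positive valuation. Thus $(R_\lambda QQ')(\lambda)$ is an element of $(\K_0')^*$ plus an element of positive valuation. In particular $v'(Y_i)=v'(\eta_i-a_i)$ and $v'(Z_\lambda)\ge\sigma$.

Powers of $\lambda$ with the same valuation are equal modulo $(\K_0')^*$. So if $v'(Z_\lambda)=\sigma$, then
$$
Z_\lambda=c_\lambda\lambda^{f_\lambda}+(\hbox{an element of valuation}>\sigma),
$$
with $c_\lambda\in(\K'_0)^*$ and $\ell'(f_\lambda)>0$. For distinct bases, the monomials $\lambda^{f_\lambda}$ are distinct modulo $(\K'_0)^*$, because the bases are multiplicatively independent. By Lemma \ref{units}, the sum of these leading terms would have valuation $\sigma$, contrary to \eqref{taylor}. Hence $v'(Z_\lambda)>\sigma$ for every base.

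Finally, choose $\lambda$ with $\min_{i\in I_\lambda}v'(Y_i)=\sigma$. By Lemma \ref{lead}, there is a monomial $\lambda^f$ of valuation $\sigma$ such that $(\lambda^{-f}Y_i)_{i\in I_\lambda}$ tends to a non-zero vector $(w_i)$ with entries in $K$. The sum $\sum_{i\in I_\lambda}P_i(a)\lambda^{-f}Y_i$ has positive valuation, and $P_i(a)$ tends to $P_i(\eta)$. In the limit, $\sum_{i\in I_\lambda}w_iP_i(\eta)=0$. This completes the proof of Lemma \ref{key}, and of Theorem \ref{reduced}. \qed

\subsection{A remark on the tools}
When there is only one base, monomials that are distinct modulo $\K_0^*$ have distinct valuations, and Lemma \ref{units} is obvious. Theorems \ref{classical}(ii), \ref{offsets} and \ref{cantor} therefore do not need the Subspace Theorem. On the other hand, our argument gives no measure of algebraic independence. Nor does it cover the derivatives of $S_\rho$, for which the limit vector in Lemma \ref{lead} need not be algebraic.

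\section{On contracted rotations}

\subsection{Proof of Theorem \ref{offsets}}
For irrational $\rho$ and $k\ge1$ we have $\lfloor k\rho\rfloor+\lfloor k(1-\rho)\rfloor=k-1$. Hence $S_\rho(\lambda)+S_{1-\rho}(\lambda)=\lambda^2/(1-\lambda)^2$, and \eqref{delta} gives
$$
\delta(\lambda,\rho)+\delta(\lambda,1-\rho)=2-\lambda .
$$
Since $\delta(\lambda,\rho)$ is strictly increasing in $\rho$, the elements of $\E_\lambda$ below $1-\lambda/2$ correspond to the slopes $\rho<1/2$. They are algebraically independent by Theorem \ref{classical}(ii). Any $2d+1$ elements of $\E_\lambda$ include $d+1$ elements no two of which are symmetric, and these are algebraically independent. \qed

\subsection{Proof of Theorem \ref{cantor}}
Let $\delta=\delta(\lambda,\rho)$. We use Coutinho's description of the limit set \cite{Co}, as presented in \cite[Section 5.1]{LN}. The function
$$
\varphi(t)=\frac{\delta}{1-\lambda}+(1-\lambda)\,S(-\rho,t-\rho;\lambda)
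$$
is a bijection from $[0,1)$ onto $C$, with $\varphi(0)=0$. It conjugates the rotation by $\rho$ to $f$. Write $x_i=\varphi(t_i)$ and $t_0=0$. The hypothesis says that $t_0,\dots,t_m$ are distinct modulo $\Z+\Z\rho$. So the numbers $\xi_i=S(-\rho,t_i-\rho;\lambda)$, $0\le i\le m$, come from a reduced family, and they are algebraically independent. It remains to observe that
$$
\delta=-(1-\lambda)^2\xi_0,\qquad x_i=(1-\lambda)(\xi_i-\xi_0).
$$
\qed

\section*{Appendix: two lemmas on rotations}

The first lemma is a form of the classical description of return times.

\begin{lemma}\label{returns}
Let $p/q$ and $p'/q'$ be consecutive convergents of an irrational number $\rho$, with $2\le q<q'$, and let $t\in\R$. The sequence
$$
\lfloor(k+q)\rho+t\rfloor-\lfloor k\rho+t\rfloor-p\qquad(k\ge0)
$$
is, up to a fixed sign, the indicator of a set $\{d_0<d_1<\cdots\}$. Moreover
$$
d_i=d_0+iq'+b_iq,\qquad b_0=0,\quad b_{i+1}-b_i\in\{0,1\},\quad |b_i-\beta i|<1,
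$$
where $\beta=|q'\rho-p'|/|q\rho-p|\in(0,1)$.
\end{lemma}

\begin{proof}
Put $\epsilon=q\rho-p$ and $\epsilon'=q'\rho-p'$. They have opposite signs, and $|\epsilon'|<|\epsilon|$. Let $U=[1-\epsilon,1)$ if $\epsilon>0$, and $U=[0,-\epsilon)$ otherwise. The $k$-th term equals the sign of $\epsilon$ if $\{k\rho+t\}\in U$, and it is $0$ otherwise.

By the best approximation property of convergents, two visits to $U$ are at least $q'$ apart. If $x\in U$, then $x+\epsilon'$ or $x+\epsilon'+\epsilon$ lies in $U$. Thus each visit is followed by another one after $q'$ or $q'+q$ steps. There is no visit in between, since $q'+q<2q'$. Finally, $\{d_0\rho+t\}+i\epsilon'+b_i\epsilon\in U$, so $|i\epsilon'+b_i\epsilon|<|\epsilon|$.
\end{proof}

The second lemma is the only place in the proof of Theorem \ref{reduced} where conditions (b) and (c) of Definition 2 are used.

\begin{lemma}\label{tails}
Let $(\rho_j,t_j,\lambda)$, $1\le j\le J$, be a reduced family with a single base. Let $u=\sum c_jS(\rho_j,t_j;z)$, with complex coefficients $c_j$ not all zero. Let $A$ be a polynomial with $A(\lambda)\ne0$, and write $Au=\sum w_kz^k$. Then the tails $\sum_{k\ge0}w_{r+k}\lambda^k$, $r\ge0$, take infinitely many values.
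\end{lemma}

\begin{proof}
Assume that $c_1\ne0$. Write $A=\sum A_sz^s$, and put $\gamma_k=\sum_{s\ge-k}A_s\lambda^{k+s}$ for $k\ge-\deg A$. Thus $\gamma_k=A(\lambda)\lambda^k$ for $k\ge0$. For $r\ge\deg A$, the $r$-th tail equals
$$
\sum_jc_j\sum_k\gamma_k\lfloor(r+k)\rho_j+t_j\rfloor=\alpha r+\alpha'-\Psi(r\rho_1,\dots,r\rho_J),
$$
where $\alpha,\alpha'$ are constants and
$$
\Psi(x)=\sum_jc_j\sum_k\gamma_k\{x_j+k\rho_j+t_j\},\qquad x\in(\R/\Z)^J .
$$
Suppose that the tails take finitely many values. Since $\Psi$ is bounded, $\alpha=0$. So the values of $\Psi$ at the points $(r\rho_j)_j$, $r\ge\deg A$, form a finite set $V$. These points are dense in a compact subgroup $X$ of the torus.

Fix $k\ge0$, and consider the fibre $X_k=\{x\in X:\ x_1+k\rho_1+t_1=0\}$ with its Haar measure. We claim that almost every $x\in X_k$ satisfies $x_j+k'\rho_j+t_j\ne0$ for all $(j,k')\ne(1,k)$. If $\rho_j=\rho_1$, then $x_j=x_1$ on $X$, and this follows from condition (c) and the irrationality of $\rho_1$. Otherwise, condition (b) and Kronecker's theorem show that $(x_1,x_j)$ maps $X$ onto $(\R/\Z)^2$. Then $x_j$ is uniformly distributed on $X_k$, and the claim follows.

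Choose such a point $x$. The projection $x\mapsto x_1$ from $X$ onto $\R/\Z$ is open. So we can approach $x$ by points $(r\rho_j)_j$ whose first coordinate tends to $x_1$ from either side. By dominated convergence, $\Psi$ has a limit in each case, and the two limits differ by $c_1\gamma_k$. Both limits lie in $V$. Hence the distinct numbers $c_1A(\lambda)\lambda^k$, $k\ge0$, all lie in the finite set $V-V$, which is absurd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF1} B. Adamczewski and C. Faverjon, \emph{Mahler's method in several variables II: Applications to base change problems and finite automata}, preprint (2018).

\bibitem{AF2} B. Adamczewski and C. Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris 361 (2023), 1011--1028.

\bibitem{Ad} W. W. Adams, \emph{The algebraic independence of certain Liouville continued fractions}, Proc. Amer. Math. Soc. 95 (1985), 512--516.

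\bibitem{Be} J.-P. B\'ezivin, \emph{Sur un th\'eor\`eme de G. P\'olya}, J. reine angew. Math. 364 (1986), 60--68.

\bibitem{Bu} Y. Bugeaud, \emph{Dynamique de certaines applications contractantes, lin\'eaires par morceaux, sur $[0,1)$}, C. R. Acad. Sci. Paris S\'er. I 317 (1993), 575--578.

\bibitem{BKLN} Y. Bugeaud, D. H. Kim, M. Laurent and A. Nogueira, \emph{On the Diophantine nature of the elements of Cantor sets arising in the dynamics of contracted rotations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 22 (2021), 1691--1704.

\bibitem{BL} Y. Bugeaud and M. Laurent, \emph{Transcendence and continued fraction expansion of values of Hecke--Mahler series}, Acta Arith. 209 (2023), 59--90.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Some new applications of the Subspace Theorem}, Compositio Math. 131 (2002), 319--340.

\bibitem{Co} R. Coutinho, \emph{Din\^amica simb\'olica linear}, Ph.D. thesis, Technical University of Lisbon, 1999.

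\bibitem{Ev} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. 53 (1984), 225--244.

\bibitem{Fl} Y. Z. Flicker, \emph{Algebraic independence by a method of Mahler}, J. Austral. Math. Soc. Ser. A 27 (1979), 173--188.

\bibitem{LN} M. Laurent and A. Nogueira, \emph{Rotation number of contracted rotations}, J. Mod. Dyn. 12 (2018), 175--191; arXiv:1704.05130.

\bibitem{LR} A. H. Lightstone and A. Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, 1975.

\bibitem{LP} J. H. Loxton and A. J. van der Poorten, \emph{Arithmetic properties of certain functions in several variables III}, Bull. Austral. Math. Soc. 16 (1977), 15--47.

\bibitem{LOW} F. Luca, J. Ouaknine and J. Worrell, \emph{Transcendence of Sturmian numbers over an algebraic base}, arXiv:2308.13657.

\bibitem{Mah} K. Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. 101 (1929), 342--366.

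\bibitem{Mas} D. W. Masser, \emph{Algebraic independence properties of the Hecke--Mahler series}, Quart. J. Math. Oxford 50 (1999), 207--230.

\bibitem{Ng} Q.-K. Nguyen, \emph{Transcendence and measures via the refined Diophantine exponent}, arXiv:2605.30606.

\bibitem{Ni} Ku. Nishioka, \emph{Conditions for algebraic independence of certain power series of algebraic numbers}, Compositio Math. 62 (1987), 53--61.

\bibitem{NST} Ku. Nishioka, I. Shiokawa and J. Tamura, \emph{Arithmetical properties of a certain power series}, J. Number Theory 42 (1992), 61--87.

\bibitem{SS} J. Seo and W. Steiner, \emph{Transcendence of dendric beta-expansions with pure discrete spectrum}, arXiv:2610.00856.

\end{thebibliography}

\end{document}
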